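\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{defn}[thm]{Definition}

\newcommand{\mbb}[1]{\mathbb #1}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\wh}{\widehat}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\cha}{\operatorname{char}}
\newcommand{\Frac}{\operatorname{frac}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sep}{\mathrm{sep}}

\title{The Grunwald problem for semi-global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
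Let $F$ be the function field of a curve over a complete discretely valued field whose residue field $k$ is finite or algebraically closed. We show that the Grunwald problem over $F$ is solvable for all finite groups if and only if $F$ and $k$ have the same characteristic. In mixed characteristic it is solvable for all groups of order prime to $\cha(k)$. For such groups and an arbitrary perfect residue field, we give a criterion in terms of R-equivalence over $k$. As an application we solve the Grunwald problem for all finite groups over $\mbb C((x,y))$, over $\mbb F_q((x,y))$, and over their finite separable extensions.
\end{abstract}

\section{Introduction}

This paper concerns Galois extensions with prescribed local behavior, over a one-variable function field $F$ over a complete discretely valued field $K$. The prime divisors on the regular models of $F$ define discrete valuations, which we call the places of $F$. Suppose that we are given a finite group $G$, a finite set $S$ of places, and a $G$-Galois \'etale algebra over the completion $F_v$ for each $v \in S$. Does one $G$-Galois extension of $F$ induce all of them? In other words, is the map
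\[H^1(F,G) \to \prod_{v \in S} H^1(F_v,G)\]
onto? If it is onto for every $S$, we say that $G$ has the {\em Grunwald property} over $F$.

Over number fields this is the classical Grunwald problem. It was settled for cyclic groups by Wang \cite{Wang}. There are positive results for groups that have a generic extension \cite{Sal82}, for solvable groups of order prime to the number of roots of unity \cite{Neu}, and for supersolvable groups at places not dividing $|G|$ \cite{HW}. For general $G$, even this last form of the problem contains the inverse Galois problem (see \cite{Har}, \cite{DLN}). Over our fields $F$, approximation and local-global results have been obtained for connected groups, for groups of multiplicative type, and for homogeneous spaces with connected or commutative stabilizers (e.g., \cite{CGP}, \cite{CH}, \cite{HSS}, \cite{Linh}, \cite{GL}). For an arbitrary finite group, a cover of a $K$-curve can be constructed with a given fiber at one rational point (\cite{CT}, \cite{MB01}). The problem of prescribing several fibers was related to R-equivalence in \cite{Kol}, \cite{Gil} and \cite{MB03}, where local fields $K$ were studied in particular. Those results concern unramified extensions at places that are trivial on $K$, and we make no claim to that case.

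We answer the question for all places and all local extensions. Let $k$ be the residue field of $K$, and suppose that it is finite or algebraically closed. We prove that every finite group has the Grunwald property over $F$ if and only if $\cha(K)=\cha(k)$ (Corollary~\ref{iff}). In mixed characteristic $(0,p)$, the property holds for every group of order prime to $p$ (Corollary~\ref{finite k}); this applies for example to function fields of $p$-adic curves. But it fails, at a single place, for an explicit $p$-group. We do not determine which groups of order divisible by $p$ have the property in mixed characteristic.

If $k$ is merely perfect, there is one further obstruction. We show that a group $G$ of order prime to $\cha(k)$ has the Grunwald property over all one-variable function fields over $K$ if and only if the $G$-torsors over each finite extension of $k$ are all R-equivalent.

Our construction follows the pattern of \cite[Theorem~2.6]{HHKPS}, where a local separable extension is spread over the neighboring components of a model, made trivial along the branches that lead away from them, and then patched to trivial algebras. The global extension produced there need not be Galois. Here the group has to be kept fixed, and in general the extension cannot then be made trivial in one step. We first remove the inertia, and then remove the residue extension along a chain of exceptional curves.

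As an application, we find that every finite group has the Grunwald property over each finite separable extension of $k((x,y))$, for $k$ finite or algebraically closed; wild ramification is allowed. We also obtain weak approximation for the varieties $\SL_N/H$ over fields such as $\mbb C((x,y))$ and $\mbb C((t))(x)$, for every complex linear algebraic group $H$.

The paper is organized as follows. Section~\ref{real sec} contains the positive results. The local step is in Section~\ref{local subsec} (Proposition~\ref{branch to point}), the patching argument is in Section~\ref{global subsec} (Theorem~\ref{main}), and the applications are in Section~\ref{applic subsec} (Corollaries~\ref{local cor} and~\ref{WA}). Section~\ref{obstr sec} shows that neither hypothesis of Theorem~\ref{main} can be dropped. Section~\ref{R subsec} treats the hypothesis on R-equivalence (Theorem~\ref{converse}), and Section~\ref{mixed subsec} treats the one on the characteristic (Theorem~\ref{mixed}).

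\section{Realizing local Galois extensions} \label{real sec}

\subsection{Descent from a branch to a point} \label{local subsec}

Throughout, $K$ is a complete discretely valued field with valuation ring $T$, uniformizer $t$, and {\em perfect} residue field $k$. We work in the framework of \cite{HH} and \cite{HHKPS}.

\begin{defn}
A {\em semi-global field} over $K$ is a finitely generated extension $F/K$ of transcendence degree one. A {\em model} of $F$ is an integral normal scheme $\mc X$, flat and projective over $T$, whose function field is $F$; we write $X$ for its closed fiber. A {\em place} of $F$ is a valuation defined by a prime divisor on some regular model. It is {\em vertical} if that divisor lies in $X$, and {\em horizontal} otherwise.
\end{defn}

\begin{notation}
For a closed point $P$ of a model, $k(P)$ denotes the residue field, $R_P$ the local ring, $\wh R_P$ its completion, and $F_P$ the fraction field of $\wh R_P$. For a height one prime $\wp$ of $\wh R_P$, we write $F_\wp$ for the completion of $F_P$ at $\wp$. We call $\wp$ a {\em branch} if $t \in \wp$, and we call it {\em regular} if $\wh R_P$ and $\wh R_P/\wp$ are both regular.

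For a nonempty irreducible affine open subset $U \subset X$, let $\wh R_U$ be the $t$-adic completion of the ring of functions in $F$ that are regular along $U$, and put $F_U=\Frac(\wh R_U)$. Then $F_U \subset F_v \subset F_\wp$, where $v$ is the place given by the closure of $U$, and $\wp$ is any branch on that closure.

A horizontal prime divisor is finite over $T$, so it is the spectrum of a complete local ring. It therefore defines a prime $\wp$ of $\wh R_P$ at its unique closed point $P$, and $F_\wp$ is the completion of $F$ at the corresponding place.
\end{notation}

Finite groups $G$ will be constant group schemes. We identify isomorphism classes of $G$-torsors over a field $E$ with conjugacy classes of continuous homomorphisms $\Gal(E) \to G$. A $G$-torsor over $k(P)$ extends uniquely to $\wh R_P$, and so defines a torsor over any field containing $F_P$; we call this its {\em lift}. In the same way, a $G$-torsor over the reduced scheme $U$ has a lift to $F_U$. We will use patching in the following form (\cite[Theorem~7.1]{HH}; see also \cite[Section~3.2]{HHKPS}).

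\begin{thm} \label{patching}
Let $\mc P$ be a finite set of closed points of a model that meets every irreducible component of $X$ and contains all the points where two components meet. Let $\mc U$ be the set of components of $X \smallsetminus \mc P$. Suppose given a $G$-torsor $\tau_\xi$ over $F_\xi$ for each $\xi \in \mc P \cup \mc U$, such that $\tau_P$ and $\tau_U$ become isomorphic over $F_\wp$ whenever $\wp$ is a branch at $P$ on the closure of $U$. Then some $G$-torsor over $F$ induces all the $\tau_\xi$.
\end{thm}

We say that $G$ is {\em good} for $K$ if $\cha(K)=\cha(k)$, or if $\cha(k)$ does not divide $|G|$. Wild inertia will be handled by the following standard consequence of Artin--Schreier theory (compare \cite{Ha}).

\begin{lemma} \label{p-groups}
Let $E$ be a field of characteristic $p>0$, and let $E_1,\dots,E_r$ be its completions at pairwise inequivalent discrete valuations. Let $N$ be a finite $p$-group with a continuous action of $\Gal(E)$. Then $H^1(E,N) \to \prod_i H^1(E_i,N)$ is surjective.
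\end{lemma}

\begin{proof}
First let $N$ be an $\mbb F_p$-vector space. Let $\Fr$ be the endomorphism of $N \otimes_{\mbb F_p} E^\sep$ given by the $p$-th power map on the second factor. Then $\Fr-1$ is surjective with kernel $N$. By Galois descent, $N \otimes E^\sep = V \otimes_E E^\sep$ for an $E$-vector space $V$, so this module has no higher cohomology. Hence $H^1(E,N)=V/(\Fr-1)V$ and $H^2(E,N)=0$, and similarly over $E_i$. Any sufficiently small $y \in V \otimes_E E_i$ is the image under $\Fr-1$ of the convergent series $-\sum_{j \ge 0}\Fr^j(y)$. Since $V$ is dense in $\prod_i V \otimes_E E_i$, the assertion follows in this case.

In general we use induction on $|N|$. Let $M$ be the $p$-torsion subgroup of the center of $N$, and let $c_i \in H^1(E_i,N)$. The images of the $c_i$ in $H^1(E_i,N/M)$ come from a class over $E$. That class lifts to some $b \in H^1(E,N)$, because $H^2(E,M)=0$. Over $E_i$, the classes $b$ and $c_i$ differ by the action of an element of $H^1(E_i,M)$, by \cite[I.5.7]{Ser}. These elements come from $H^1(E,M)$ by the first case, and we modify $b$ accordingly.
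\end{proof}

Now let $\wp$ be a regular prime at $P$. The residue field of $F_\wp$ is itself complete and discretely valued. So $F_\wp$ carries a henselian valuation with value group $\mbb Z^2$ and residue field $k(P)$. Let $\Delta$ be the Galois group of the maximal tame extension for this valuation, and let $W$ be the kernel of $\Gal(F_\wp) \to \Delta$. Choose $\pi_1,\pi_2 \in F_\wp$ whose values form a basis of $\mbb Z^2$, together with compatible roots of them. This choice gives an identification
\[\Delta = \varprojlim \Delta_n, \qquad \Delta_n = \mu_n^2 \rtimes \Gal(k(P)),\]
where $n$ runs over the positive integers that are invertible in $k$. If $\cha(k)=0$ then $W=1$. If $\cha(k)=p>0$, then $W$ is a pro-$p$ group and $\operatorname{cd}_p(\Delta) = \operatorname{cd}_p(k(P)) \le 1$. So in both cases there is a section $\sigma:\Delta \to \Gal(F_\wp)$, by \cite[I.3.4, II.2.2]{Ser}.

Let $\tau$ be a $G$-torsor over $F_\wp$, given by $\phi:\Gal(F_\wp) \to G$. The restriction of $\phi\sigma$ to $\Gal(k(P)) \subset \Delta$ defines a $G$-torsor over $k(P)$. We call it a {\em reduction} of $\tau$; it depends on the choices just made.

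We need one more piece of notation. For a field $E \supseteq F_P$ and a pair $a=(a_1,a_2)$ of elements of $E^\times$, the Kummer cocycles of the $a_j$ and the natural map $\Gal(E) \to \Gal(k(P))$ define a homomorphism $\kappa_a:\Gal(E) \to \Delta_n$. Its conjugacy class depends only on the $a_j$ modulo $n$-th powers. For $E=F_\wp$ and $a=(\pi_1,\pi_2)$, it is the projection.

\begin{prop} \label{branch to point}
Let $G$ be good for $K$. Let $\wp$ be a regular prime at $P$, let $\tau$ be a $G$-torsor over $F_\wp$, and let $\rho$ be a reduction of $\tau$. Then there is a $G$-torsor over $F_P$ that induces $\tau$ over $F_\wp$, and that induces the lift of $\rho$ over $F_{\wp'}$ for every branch $\wp' \ne \wp$ at $P$.
\end{prop}

\begin{proof}
We begin with the tame part. In the above notation, $\phi\sigma$ factors through a homomorphism $\bar\phi:\Delta_n \to G$ for some $n$. Let $\phi_1$ be the composition of $\bar\phi$ with the projection $\Gal(F_\wp) \to \Delta_n$. The $n$-th powers are open in the multiplicative group of each completion of $F_P$. So by weak approximation there are $a_1,a_2 \in F_P^\times$ such that $a_j/\pi_j$ is an $n$-th power in $F_\wp$, and $a_j$ is an $n$-th power in each $F_{\wp'}$. Put $\psi=\bar\phi\kappa_a:\Gal(F_P) \to G$. Over each $F_{\wp'}$, this defines the lift of $\rho$. After conjugating $\kappa_a$ in $\Delta_n$, we may assume that $\psi$ restricts to $\phi_1$ on $\Gal(F_\wp)$.

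Let $N=\phi(W)$. If $N=1$, then $\phi=\phi_1$ and we are done. Otherwise $N$ is a non-trivial $p$-group with $p=\cha(k)$, and so $\cha(F_P)=p$ because $G$ is good. The image of $\psi$ lies in the image of $\phi$, and hence it normalizes $N$. Let $\Gal(F_P)$ act on $N$ by conjugation through $\psi$. Then $c(g)=\phi(g)\phi_1(g)^{-1}$ is a cocycle on $\Gal(F_\wp)$ with values in $N$. By Lemma~\ref{p-groups}, there is a cocycle $b:\Gal(F_P) \to N$ that is cohomologous to $c$ over $F_\wp$, and to the trivial cocycle over each $F_{\wp'}$. The map $g \mapsto b(g)\psi(g)$ is a homomorphism $\Gal(F_P) \to G$. It is conjugate to $\phi$ over $F_\wp$, and to $\psi$ over each $F_{\wp'}$.
\end{proof}

\subsection{The global construction} \label{global subsec}

At a vertical place we first pass from the completion to a patch (compare \cite[Section~5]{HHK}).

\begin{lemma} \label{to U}
Let $D$ be an irreducible component of the closed fiber of a regular model, with corresponding place $v$. Every $G$-torsor over $F_v$ is induced by a $G$-torsor over $F_U$, for some nonempty affine open subset $U \subset D$ that meets no other component.
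\end{lemma}

\begin{proof}
Let $\pi \in F$ be a uniformizer for $v$, and consider only those $U$ along which $\pi$ generates the ideal of $D$. Let $\mc O \subset F_v$ be the union of the rings $\wh R_U$. Each $\wh R_U$ is $\pi$-adically complete, so $(\mc O,\pi\mc O)$ is a henselian pair. The quotient $\mc O/\pi\mc O$ is the function field of $D$, and $\mc O$ lies in the valuation ring of $F_v$. Hence $\mc O$ is a henselian discrete valuation ring, and its fraction field $\bigcup_U F_U$ has completion $F_v$. These two fields thus have the same absolute Galois group. So the torsor is defined over $\bigcup_U F_U$, and hence over some $F_U$.
\end{proof}

Two $G$-torsors over a field $k'$ are {\em directly R-equivalent} if they are the fibers at $0$ and $\infty$ of a $G$-torsor over an open subset of $\mbb P^1_{k'}$. The equivalence relation that this generates is {\em R-equivalence} (see \cite{Gil}, \cite{MB03}). We consider the following condition on $k$ and $G$:
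\begin{itemize}
\item[(R)] Over each finite extension of $k$, every $G$-torsor is R-equivalent to the trivial one.
\end{itemize}

\begin{thm} \label{main}
Let $F$ be a semi-global field over $K$, and let $G$ be a finite group that is good for $K$ and satisfies {\rm (R)}. Let $S$ be a finite set of places of $F$, and for $v \in S$ let $\tau_v$ be a $G$-torsor over $F_v$. Then there is a $G$-Galois field extension of $F$ that induces $\tau_v$ for every $v \in S$.
\end{thm}

\begin{proof}
{\em Step 1:} Reduction to finding a torsor.

For each $g \in G$ we add to $S$ a new vertical place whose residue field is of the form $k'(z)$, where $k'$ contains all the roots of $Y^{|G|}-1$. There are infinitely many such places; they are obtained by blowing up a closed point, and then repeatedly blowing up a suitable closed point of the last exceptional line. By Kummer and Artin--Schreier--Witt theory, $k'(z)$ has a cyclic extension with group $\langle g \rangle$. At the new place we prescribe the $G$-torsor induced by the unramified lift of this extension. If $\Gal(F) \to G$ satisfies the enlarged set of conditions, then its image meets every conjugacy class of $G$, and so equals $G$. It is therefore enough to construct a torsor.

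\smallskip
{\em Step 2:} Choice of the model.

By embedded resolution for excellent surfaces, there is a regular model $\mc X$ on which each $v \in S$ is given by a prime divisor $D_v$, and on which the union of $X$ with the $D_v$ has regular components and normal crossings. After blowing up their points of intersection, we may assume that the $D_v$ are pairwise disjoint. For each vertical $v \in S$, Lemma~\ref{to U} provides $U_v \subset D_v$ and a torsor $\tau_{U_v}$ over $F_{U_v}$ that induces $\tau_v$. Let $\mc Q$ be the finite set consisting of the points of $D_v \smallsetminus U_v$ for $v$ vertical, and of the closed point of $D_v$ for $v$ horizontal.

Each $Q \in \mc Q$ lies on just one $D_v$. This divisor defines a regular prime $\wp_Q$ at $Q$, and $\tau_v$ induces a torsor over $F_{\wp_Q}$. Choose a reduction $\rho_0$ of that torsor. By (R), there are $G$-torsors $\rho_1,\dots,\rho_m$ over $k(Q)$, with $m \ge 1$ and $\rho_m$ trivial, and $G$-torsors $\theta_i$ over open subsets $V_i \subseteq \mbb P^1_{k(Q)}$, such that $\theta_i$ has fibers $\rho_{i-1}$ at $0$ and $\rho_i$ at $\infty$. (We suppress the dependence on $Q$ in the notation.)

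Blow up $Q$, then blow up the point over $Q$ on the proper transform of $D_v$, and continue until $m$ blow-ups have been made. The fiber over $Q$ becomes a chain $C_1,\dots,C_m$ of projective lines over $k(Q)$, which we number so that $C_1$ meets $D_v$. Put $Q_0=D_v \cap C_1$, and put $Q_i=C_i \cap C_{i+1}$ for $0<i<m$. At most one component of the original closed fiber other than $D_v$ passes through $Q$. If there is one, its proper transform meets the chain only at a rational point $Q_m \ne Q_{m-1}$ of $C_m$. If there is none, let $Q_m$ be any rational point of $C_m$ other than $Q_{m-1}$. Identify $C_i$ with $\mbb P^1_{k(Q)}$ so that $Q_{i-1}=0$ and $Q_i=\infty$, and put $U_i=V_i \smallsetminus \{0,\infty\} \subset C_i$.

These blow-ups do not change the fields $F_{U_v}$. Nor do they change the field $F_{\wp_Q}$, where we now regard $\wp_Q$ as the prime of $D_v$ at $Q_0$. Indeed, since $D_v$ is regular, the map $\wh R_Q \to \wh R_{Q_0}$ induces an extension of complete discretely valued fields with the same uniformizer and the same residue field.

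\smallskip
{\em Step 3:} The patching problem.

Carry out the above for every $Q \in \mc Q$. Let $\mc P$ consist of all the points $Q_i$, all the points of $C_i \smallsetminus V_i$, and enough further points outside the chains and the $D_v$ for Theorem~\ref{patching} to apply. The sets $U_v$ and $U_i$ are then elements of $\mc U$. We assign torsors as follows.
\begin{enumerate}[(i)]
\item To $U_v$ we assign $\tau_{U_v}$, and to $U_i$ the lift of $\theta_i$.
\item To $Q_0$ we assign a torsor that induces $\tau_v$ over $F_{\wp_Q}$, and that induces the lift of $\rho_0$ at the branch on $C_1$. This exists by Proposition~\ref{branch to point}.
\item To $Q_i$, for $1 \le i \le m$, we assign the lift of $\rho_i$.
\item A point of $C_i \smallsetminus V_i$ has a single branch, which is regular. To this point we assign a torsor that agrees over that branch with the lift of $\theta_i$, again using Proposition~\ref{branch to point}.
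\item To every other element of $\mc P \cup \mc U$ we assign the trivial torsor.
\end{enumerate}

Compatibility holds by construction at the branches on the $D_v$ and at the branches in~(iv). Let $\wp$ be the branch on $C_i$ at $Q_j$, where $j$ is $i-1$ or $i$. The two torsors over $F_\wp$ are the lifts of $\theta_i$ and of $\rho_j$, and both are unramified at $\wp$. They agree over the residue field of $F_\wp$, because $\theta_i$ is constant with fiber $\rho_j$ over the complete local ring of $C_i$ at $Q_j$. So they are isomorphic. Any remaining branch lies on a set $U$ as in~(v), and is at a point that is either as in~(v) or of the form $Q_m$. There both torsors are trivial.

Theorem~\ref{patching} now gives a $G$-torsor over $F$. It induces $\tau_v$, because $F \subset F_{U_v} \subset F_v$ if $v$ is vertical, and $F \subset F_{Q_0} \subset F_{\wp_Q} = F_v$ if $v$ is horizontal.
\end{proof}

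\begin{cor} \label{finite k}
Suppose that $k$ is finite, algebraically closed or real closed. Then {\rm (R)} holds for every finite group. Hence every group that is good for $K$ has the Grunwald property over every semi-global field over $K$.
\end{cor}

\begin{proof}
A torsor over a finite extension $k'/k$ is induced from a class $\chi \in H^1(k',\mbb Z/m)$ for some $m$. The classes that are directly R-equivalent to zero form a subgroup, so we may assume that $m$ is a prime power. If $m$ is a power of $\cha(k)$, then $\chi$ is given by a Witt vector $(a_j)$, and we use the cover of the $z$-line given by the Witt vector $(a_j/(1+z))$. Otherwise put $k''=k'(\mu_m)$. Then $\chi$ is the corestriction of the Kummer class of some $a \in k''^\times$. This is because corestriction is surjective for finite fields, and because in the other cases we may take $m \le 2$. We then use the corestriction of the Kummer cover given by $(a+z)/(1+z)$.
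\end{proof}

\begin{remark}
\begin{enumerate}[(a)]
\item Steps 2 and 3 treat the places of $S$ independently. So for any finite group $G$, a torsor with the given completions exists provided that each $\tau_v$ is induced from a subgroup $G_v \subseteq G$ that is good and satisfies (R). Over the function field of a $p$-adic curve, it thus suffices that the local Galois groups have order prime to $p$.
\item If $\cha(k)>0$, there are Galois extensions of $F_P$ that do not come from $F$, by \cite[Section~2.3]{HHKPS}. This does not affect the above proof. There the torsors over the fields $F_U$ are chosen first, and those over the fields $F_P$ are then built to match them.
\end{enumerate}
\end{remark}

\subsection{Applications to power series fields and to weak approximation} \label{applic subsec}

Let $E$ be the fraction field of a two-dimensional complete normal local domain $R$. A {\em place} of $E$ is a valuation defined by a prime divisor on a regular scheme that is projective and birational over $\Spec(R)$. The Grunwald property over $E$ refers to these places.

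\begin{cor} \label{local cor}
Let $G$ be a finite group that satisfies {\rm (R)}; for example, let $k$ be finite or algebraically closed. Then $G$ has the Grunwald property over $E$ in each of the following cases:
\begin{enumerate}[\rm (a)]
\item $E$ is a finite separable extension of $k((x,y))$.
\item $E=\Frac(T[[x]])$, and $\cha(k)$ does not divide $|G|$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $P$ be a closed point on a model $\mc X$ of a semi-global field $F$. We claim that the places $w$ of $F_P$ that are not branches restrict to distinct places of $F$, with the same completions. Suppose first that $w$ is centered at the maximal ideal. By excellence, a desingularization of $\mc X$ pulls back to a desingularization of $\Spec(\wh R_P)$ with the same fiber over $P$. The divisor of $w$ appears after finitely many blow-ups of closed points, and these can be performed on the model. The resulting divisor on the model has the same function field and the same local equation, which gives the claim. Otherwise $w$ is given by a height one prime $\mathfrak q \subset \wh R_P$ with $t \notin \mathfrak q$. Then $\wh R_P/\mathfrak q$ is a finite $T$-module, and so the dense image of $R_P$ in it is all of it. Hence $R_P/(\mathfrak q \cap R_P)$ is complete and $\mathfrak q=(\mathfrak q \cap R_P)\wh R_P$, and the claim again follows.

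Now let $S$ be a finite set of places of $E$. In case (a), choose $t=y-x^j$ such that the prime $(t)$ of $k[[x,y]]=k[[x,t]]$ lies under no place in $S$ and is unramified in the Galois closure of $E$. By \cite[Lemma~5.2]{HS}, a finite Galois extension of $k((x,t))$ that is unramified at $(t)$ comes from a finite Galois extension of $k((t))(x)$. So $E$ is a direct factor of $F \otimes_{k((t))(x)} k((x,t))$ for some finite separable extension $F$ of $k((t))(x)$. That is, $E=F_P$ for a closed point $P$ on the normalization of $\mbb P^1_{k[[t]]}$ in $F$. No place in $S$ is a branch, so the assertion follows from the claim and Theorem~\ref{main}.

In case (b), we have $E=F_P$ with $F=K(x)$, and the only branch is $\wp=(t)$. A $G$-torsor over $F_\wp$ factors through $\kappa_{(t,x)}$, which is defined over $F$. So it is induced from the completion $F_v \subset F_\wp$ at the place $v$ given by the closed fiber of $\mbb P^1_T$. If $\wp \in S$, we replace it by $v$, and conclude as before.
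\end{proof}

The relation between the Grunwald property and weak approximation is well known (see \cite{Har}). It gives the following.

\begin{cor} \label{WA}
Let $k$ be algebraically closed of characteristic zero, and let $E$ be a finite extension of $k((t))(x)$ or of $k((x,y))$. Let $H$ be any closed $k$-subgroup of $\SL_N$, and put $Z=\SL_N/H$. Then $Z(E)$ is dense in $\prod_{v \in S} Z(E_v)$ for every finite set $S$ of places.
\end{cor}

\begin{proof}
For each field $L \supseteq k$, the $\SL_N(L)$-orbits on $Z(L)$ are in natural bijection with $H^1(L,H)$, since $H^1(L,\SL_N)$ is trivial. By \cite[Theorem~1.1]{CGR}, there is a finite subgroup $G \subseteq H$ such that $H^1(L,G) \to H^1(L,H)$ is surjective for every such $L$. So $H^1(E,H) \to \prod_{v \in S} H^1(E_v,H)$ is surjective, by Corollaries~\ref{finite k} and~\ref{local cor}. Thus for given points $z_v \in Z(E_v)$ there is a point $z \in Z(E)$ with $z_v=g_vz$, where $g_v \in \SL_N(E_v)$. It remains to approximate the $g_v$ by an element of $\SL_N(E)$.
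\end{proof}

\section{Obstructions} \label{obstr sec}

\subsection{The obstruction from the residue field} \label{R subsec}

For groups of order invertible in $k$, condition (R) is also necessary. The proof is a version for torsors of the familiar specialization of R-equivalence.

\begin{thm} \label{converse}
Suppose that $\cha(k)$ does not divide $|G|$. Then $G$ has the Grunwald property over every semi-global field over $K$ if and only if {\rm (R)} holds.
\end{thm}

\begin{proof}
One implication is Theorem~\ref{main}. For the other, let $\rho$ be a $G$-torsor over a finite extension $k'/k$, and put $n=|G|$. Let $K'/K$ be the unramified extension with residue field $k'$, and let $T'$ be its valuation ring. By hypothesis, there is a $G$-torsor $\tau$ over $F=K'(x)$ that is the lift of $\rho$ at the place $x=0$ and is trivial at the place $x=\infty$. Let $D_0,D_\infty$ be the divisors of these places. Blow up closed points of $\mbb P^1_{T'}$ until the union of $X$, $D_0$, $D_\infty$ and the branch locus of $\tau$ has regular components and normal crossings.

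Over an algebraic closure of $k'$, the reduced closed fiber is a tree of projective lines. The sections $D_0,D_\infty$ meet it at $k'$-points, so the Galois group fixes each line and each node in the shortest chain that joins those points. This chain therefore consists of lines $C_1,\dots,C_m$ over $k'$, with rational points $P_0=D_0 \cap C_1$, $P_i=C_i \cap C_{i+1}$, and $P_m=C_m \cap D_\infty$.

Let $a$ be a pair of local equations for the two divisors through $P_i$. By Abhyankar's Lemma, $\tau$ is given over $F_{P_i}$ by $\psi_i\kappa_a$ for some $\psi_i:\Delta_n \to G$. Pulling $\tau$ back along a section of $\Gal(F_{P_i}) \to \Gal(k')$ gives a torsor over $k'$, which is the composition of $\psi_i$ with a section of $\Delta_n \to \Gal(k')$. The latter sections are given up to conjugacy by Kummer classes of pairs $b_1,b_2 \in k'^\times$. Replacing $b_j$ by $(b_j+z)/(1+z)$ shows that all the resulting torsors lie in one R-equivalence class $r_i$. Using sections through the completions at $D_0$ and $D_\infty$, we see that $r_0$ is the class of $\rho$ and that $r_m$ is trivial.

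It remains to show that $r_{i-1}=r_i$. Let $\pi \in F$ be a uniformizer at $C_i$. Let $z \in F$ restrict to a coordinate on $C_i$ with its zero at $P_{i-1}$ and its pole at $P_i$. Over $F(\sqrt[n]{\pi},\sqrt[n]{z})$, the torsor $\tau$ is unramified at the place over $C_i$. It therefore defines a torsor $\theta$ over the residue field $k'(\sqrt[n]{z})$. Let $\wp$ be the branch on $C_i$ at $P_{i-1}$. The rank two valuation of $L=F_\wp(\sqrt[n]{\pi},\sqrt[n]{z})$ has residue field $k'$, and $\tau$ is unramified for this valuation because $G$ has exponent dividing $n$. So $\theta$ is unramified at $0$, and its fiber there is the pullback of $\tau$ along a section of $\Gal(L) \to \Gal(k')$. This fiber lies in $r_{i-1}$. In the same way, $\theta$ is unramified at $\infty$, with fiber in $r_i$.
\end{proof}

\subsection{Failure in mixed characteristic} \label{mixed subsec}

We now assume that $\cha(K)=0$ and $\cha(k)=p>0$. The obstruction will be an unramified Brauer class, as in Saltman's work on Noether's problem \cite{Sal84}. The group is a semidirect product of the kind used for number fields in \cite{DLN}.

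Put $n=p^3$ and $\Gamma=(\mbb Z/p)^3$. Let $A$ be the quotient of the group ring $(\mbb Z/n)[\Gamma]$ by the subgroup generated by the sum of the elements of $\Gamma$, and define
\[G_p = A \rtimes \Gamma.\]
Let $E$ be a field of characteristic zero with a chosen primitive $n$-th root of unity. Then $G_p$ embeds in $\operatorname{PGL}_n(E)$, with $A=\mu_n^\Gamma/\mu_n$ acting by diagonal matrices and $\Gamma$ acting by its regular representation. So a $G_p$-torsor $\tau$ over $E$ defines a central simple algebra of degree $n$, whose class we denote by $\gamma(\tau) \in \Br(E)$.

\begin{lemma} \label{Brauer}
\begin{enumerate}[\rm (a)]
\item The class $p^2\gamma(\tau)$ is unramified at every discrete valuation of $E$ of residue characteristic zero.
\item Every class in $\Br(E)$ that is split by a $\Gamma$-Galois field extension of $E$ has the form $\gamma(\tau)$.
\end{enumerate}
\end{lemma}

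\begin{proof}
(a) The algebra of diagonal matrices twists to a $\Gamma$-Galois \'etale subalgebra of dimension $n$. So $\gamma(\tau)$ is split by a Galois field extension whose group is contained in $\Gamma$. At the given valuation, the inertia group of this extension is cyclic, and so the ramification index $e$ divides $p$. Let $\chi$ be the residue of $\gamma(\tau)$. Then $e\chi$ becomes trivial over the residue field extension, whose Galois group has exponent dividing $p$. Hence $pe\chi=0$, and so $p^2\chi=0$.

(b) Let $M/E$ be the given extension, and consider the torus $\mc T=R_{M/E}\mbb G_m/\mbb G_m$. The twist $A_M$ of $A$ by $M$ is the $n$-torsion subgroup of $\mc T$. The group $H^1(E,\mc T)=\Br(M/E)$ is killed by $n$, so $H^1(E,A_M)$ maps onto it. A class in $H^1(E,A_M)$ defines a $G_p$-torsor $\tau$. Its image in $\Br(M/E)$ is $\gamma(\tau)$, because the twisting cocycle lifts to $\operatorname{GL}_n$.
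\end{proof}

We will also use a theorem of Bloch and Kato \cite[Theorem~1.4]{BK}. Let $B'$ be the strict henselization, at a point of the closed fiber, of a smooth scheme over a complete discrete valuation ring of mixed characteristic $(0,p)$. The theorem says that $H^2(B'[1/p],\mu_p^{\otimes 2})$ is generated by symbols of units of $B'[1/p]$.

\begin{thm} \label{mixed}
Let $F$ be any semi-global field over $K$, where $\cha(K)=0$ and $\cha(k)=p>0$. Then there are a place $v$ of $F$ and a $G_p$-torsor over $F_v$ that is not induced by any $G_p$-torsor over $F$.
\end{thm}

\begin{proof}
{\em Step 1:} The place.

Choose a horizontal place of $F$ whose residue field $K'$ contains $\mu_n$, and let $y \in F$ be a uniformizer there. Thus $F \subset K'((y))$. Let $T'$ be the valuation ring of $K'$, with uniformizer $\pi$ and residue field $k'$. Choose generators $g_1,\dots,g_r \in K'[[y]]$ of $F$ over $K$, such that the constant term $c$ of $g_1$ generates $K'$ over $K$. These series are algebraic over $K'(y)$, so they have positive radius of convergence. After dividing $y$ by a power of $p$, we may assume that they lie in $T'[[y]][1/p]$. Let $B$ be the henselization of $T'[y]$ at $(\pi,y)$, which consists of the elements of $T'[[y]]$ that are algebraic over $T'[y]$. Then $F \subset \Frac(B)$.

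Let $L$ be the completion of $K'(z)$ for the Gauss valuation; it has uniformizer $\pi$ and residue field $k'(z)$. For $m \ge 3$, the substitution $y=p^mz$ embeds $T'[[y]]$, and hence $F$, in $L$. Let $v$ be the induced valuation on $F$. Since $z \in F$, the residue field of $v$ is transcendental over $k$, and so $v$ is a vertical place. Fix $m$ so large that $g_1$ is closer to $c$ than any other $K$-conjugate of $c$ is. By Krasner's Lemma, $c \in F_v$. So $F_v=L$.

Let $\breve K$ be the completed maximal unramified extension of $K'$, with valuation ring $\breve T$. Let $\breve L \supseteq L$ be the completion of $\breve K(z)$ for the Gauss valuation.

\smallskip
{\em Step 2:} The local torsor.

Let $e$ be the absolute ramification index of $K'$. Since $\mu_n \subset K'$, we have $pe/(p-1) \ge p^3 > p+1$. If a principal unit $1+a \in \breve K$ is a $p$-th power, then the valuation of $a$ is either divisible by $p$ or at least $pe/(p-1)$. It follows that $\pi$, $1+\pi$ and $1+\pi^{p+1}$ are independent modulo $p$-th powers in $\breve K$. Their $p$-th roots therefore generate a totally ramified $\Gamma$-Galois extension $M_0/K'$. So $M=M_0L$ is a $\Gamma$-Galois field extension of $L$.

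Let $\chi$ be the unramified character of $L$ of order $n$ that lifts the Artin--Schreier--Witt character of $k'(z)$ given by $(z,0,0)$. Consider the class $\gamma=(\chi,\pi) \in \Br(L)$ of the corresponding cyclic algebra. Since $M_0/K'$ has ramification index $n$ and $k'$ is perfect, $\pi$ is the product of an $n$-th power and a principal unit in $M_0$. Principal units are norms from unramified extensions, so $M$ splits $\gamma$. By Lemma~\ref{Brauer}(b), $\gamma=\gamma(\tau_v)$ for some $G_p$-torsor $\tau_v$ over $L=F_v$.

The character $p^2\chi$ corresponds to the equation $Y^p-Y=z$ over the residue field, so it remains non-trivial over $\breve L$. The uniformizer $\pi$ of $\breve L$ is not a norm from a non-trivial unramified extension. Hence $p^2\gamma$ is non-zero in $\Br(\breve L)$.

\smallskip
{\em Step 3:} The contradiction.

Suppose that $\tau_v$ is induced by a torsor $\tau$ over $F$. Regard $\tau$ as a torsor over $\Frac(B)$, which contains $\mu_n$, and put $\alpha=p^2\gamma(\tau)$. This class is killed by $p$. By Lemma~\ref{Brauer}(a), it is unramified on the Dedekind domain $B[1/p]$, and so it comes from $H^2(B[1/p],\mu_p) \cong H^2(B[1/p],\mu_p^{\otimes 2})$.

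Let $B' \subset \breve T[[y]]$ be the strict henselization of $B$. By the theorem of Bloch and Kato, $\alpha$ becomes a sum of symbols of units over $B'[1/p]$. Each such unit is the product of an element of $\breve K^\times$ and an element of $1+y\breve T[[y]]$. In $\breve L$, the second factor is congruent to $1$ modulo $p^3$, and so it is a $p$-th power. Thus the image of $\alpha$ in $\Br(\breve L)$ comes from $\Br(\breve K)$, which is zero because $\breve K$ has algebraically closed residue field. But that image is $p^2\gamma$, contradicting Step~2.
\end{proof}

Combining Theorem~\ref{mixed} with Corollary~\ref{finite k}, we obtain:

\begin{cor} \label{iff}
Let $F$ be a semi-global field over $K$, and suppose that $k$ is finite or algebraically closed. Then every finite group has the Grunwald property over $F$ if and only if $\cha(K)=\cha(k)$.
\end{cor}

\begin{remark}
By Lemma~\ref{to U}, the torsor in Theorem~\ref{mixed} is defined over some field $F_U$. So in mixed characteristic there are $G_p$-torsors over $F_U$ that do not descend to $F$, although every finite separable extension of $F_U$ descends as a field extension (see \cite[Proposition~2.4]{HHKPS}). The obstruction to descending the group action was an unramified Brauer class. We do not know whether such classes account for every failure of the Grunwald property when $k$ is finite or algebraically closed.
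\end{remark}

\end{document}
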